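\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calO}{\mathcal O}
\newcommand{\Kbar}{\overline K}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\rD}{\mathrm D}
\newcommand{\rS}{\mathrm S}
\newcommand{\GRep}{\mathrm{Vect}(X_{\mathrm{pro\acute et}},\widehat{\mathcal O}_X)}

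\title[Arithmetic Simpson correspondence without smallness]{The arithmetic $p$-adic Simpson correspondence without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth rigid space over a discretely valued $p$-adic field $K$ with perfect residue field. We describe the generalised representations on $X$ as Higgs bundles with Sen operator, twisted by a Brauer class on the line of Sen weights, and we compute this class by a reciprocity law. We find the largest disc of weights on which the twist can be removed, and the fields $K$ for which it can be removed on every proper $X$. For proper $X$ and arbitrary $K$, we determine which arithmetic Higgs bundles come from generalised representations. These bundles need not descend to $K$. This answers one question of Min and Wang for proper spaces, and a second one in the negative.
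\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The $p$-adic Simpson correspondence of Faltings \cite{Fal} compares generalised representations, that is, pro-\'etale vector bundles, with Higgs bundles. Over an algebraically closed field it was first constructed for small objects and for curves. Heuer \cite{Heu} removed the smallness condition on all smooth proper spaces. On a general smooth space, Bhatt and Zhang replace Higgs bundles by Higgs bundles twisted by a gerbe on the cotangent bundle (cf. \cite[\S4]{Bha}, \cite{RC}).

Over a discretely valued field $K$, a Sen operator accompanies the Higgs field. For $X$ of good reduction, Min and Wang \cite{MW} identified rational Hodge--Tate crystals with Higgs bundles on $X$ carrying a small Sen operator, and embedded them into generalised representations. Ansch\"utz, Heuer and Le Bras \cite{AHLB} determined the image. In the other direction, Min and Wang attached to every generalised representation $V$ a Higgs bundle with Sen operator $\rD(V)$ over $C=\widehat{\Kbar}$. They asked two questions \cite[Questions 1.14, 7.20 and 7.21]{MW}:
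\begin{itemize}
\item Which objects are of the form $\rD(V)$?
\item Is $\rD(V)$ always defined over $K$?
\end{itemize}
For a point, the answers are due to Sen \cite{Sen} and Fontaine \cite{Fon}. In this paper we treat the correspondence over $K$ with no condition on the Sen operator and no integral model.

\subsection{Main result}
We use the notations of \S\ref{Notations}. In particular, $\kappa$ is the residue field of $K$, and $a=\pi E'(\pi)$, where $E$ is the Eisenstein polynomial of a uniformizer $\pi$.

\subsubsection{Statement of main result}
A \emph{Higgs--Sen bundle} on $X$ is a triple $(H,\theta,\phi)$, where $H$ is a vector bundle, $\theta:H\to H\otimes\Omega^1_X$ is a Higgs field, and $\phi$ is an endomorphism of $H$ with
\[\phi\theta=\theta(\phi+1).\]
These form a category $\HS(X)$. The eigenvalues of $\phi$ at classical points are the \emph{weights}. Once a basis of $C(1)$ is chosen, $\HS(X_C)$ is the category of arithmetic Higgs bundles of \cite{MW}. Consider the condition
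\begin{equation}\tag{$*$}
\text{no finite extension of $\kappa$ has degree divisible by $p$.}
\end{equation}
It holds, for example, when $\kappa$ is algebraically closed.

\begin{thm}[Theorem \ref{Thm-Untwist} and Corollary \ref{Cor-Sharp}]\label{Intro-Untwist}
Let $X$ be a smooth rigid space over $K$.
\begin{enumerate}
\item Higgs--Sen bundles on $X$ with weights in the disc $|s|<|a|^{-1}$ are equivalent to generalised representations on $X$ with weights in this disc.
\item If $(*)$ holds and $X$ is proper, there is an equivalence
\[\HS(X)\simeq\GRep.\]
\end{enumerate}
Both equivalences preserve ranks, tensor products and duals, and identify $\rD$ with extension of scalars to $C$. The hypotheses are optimal: for every $K$, assertion {\rm(1)} fails for the closed disc $|s|\le|a|^{-1}$ and some $X$, and if $(*)$ fails, then {\rm(2)} fails for some $X$.
\end{thm}

When $(*)$ fails, as it does for finite extensions of $\Q_p$, the defect is measured by a class $\beta(s)\in\Br(K(s))$ attached to each weight $s$. Let $X$ be proper and let $I$ be an indecomposable Higgs--Sen bundle on $X_{\Kbar}$. It has a field of moduli $K_I$ and a descent obstruction $\ob(I)\in\Br(K_I)$. Its weights lie in one class $s_I+\Z$, with $s_I\in K_I$ (cf. Construction \ref{Construction-ob}). Let $d(I)$ be the index of $\beta(s_I)-\ob(I)\in\Br(K_I)$.

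\begin{thm}[Theorem \ref{Thm-Proper}]\label{Intro-Proper}
Let $X$ be smooth and proper over any $K$. An arithmetic Higgs bundle on $X_C$ is of the form $\rD(V)$ if and only if it is isomorphic to
\[\bigoplus_I I_C^{\oplus m(I)},\]
where the multiplicity $m(I)$ is constant on $G_K$-orbits and divisible by $d(I)$. In this case $V$ is unique up to isomorphism. If $K/\Q_p$ is finite, then $d(I)$ is the order of
\[\Tr_{K_I/\Q_p}(s_I)+\inv(\ob(I))\in\Q/\Z,\]
where the trace is read in $\Q_p/\Z_p\subset\Q/\Z$.
\end{thm}

\begin{thm}[Theorem \ref{Thm-Descent}]\label{Intro-Descent}
The bundle $\rD(V)$ is defined over $K$ for all smooth proper $X$ and all $V$ if and only if $(*)$ holds. For every $K$, there is a $V$ on the closed unit polydisc of dimension three such that $\rD(V)$ is not defined over $K$.
\end{thm}

\subsubsection{The twist and its class}
The proofs rest on a description of generalised representations as modules over cyclic algebras, valid on every smooth $X$ (Theorem \ref{Thm-Twisted}). The class $\beta(s)$ is the class of such an algebra. We compute it over an arbitrary perfect residue field, which lets us detect it at Gauss points as well as at classical points.

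\begin{thm}[Theorem \ref{Thm-Reciprocity}]\label{Intro-Reciprocity}
Let $L$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$. For $s\in L$, the residue of $\beta(s)$ is the Artin--Schreier--Witt character of $-\Tr_{L/W(k)[1/p]}(s)$.
\end{thm}

The same algebras determine the Sen polynomials that occur on affinoids of dimension at most two (Proposition \ref{Prop-Polynomial}).

\begin{rmk}
We compare these results with earlier work.
\begin{enumerate}
\item The use of cyclic algebras comes from Sen \cite{Sen} and Fontaine \cite{Fon}, and Theorem \ref{Intro-Proper} for a point is their classification. The Sen operator in families, and the decomposition by weights modulo $\Z$, appear in the work of Shimizu \cite{Shi} and Petrov \cite{Pet}.
\item The functor in Theorem \ref{Intro-Untwist}(1) is given by the cocycle of \cite{MW}. For good reduction and weights in $\Z+E'(\pi)^{-1}\mathfrak m_{\Kbar}$, the equivalence is contained in \cite{MW,AHLB}. The larger disc is the log-prismatic range of Gao--Min--Wang \cite{GMW}. What we add is that no model is needed and that this radius is optimal.
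\item Theorem \ref{Intro-Untwist}(2) is an arithmetic counterpart of Heuer's theorem. His choice of an exponential is replaced by the cocycle of Lemma \ref{Lem-Exponential}.
\item Ansch\"utz, Le Bras, Rodr\'iguez Camargo and Scholze \cite{ALRS} identify generalised representations with vector bundles on an analytic Hodge--Tate stack. Theorem \ref{Thm-Twisted} is an elementary finite-level statement of the same kind, and follows quickly from known decompletion results. Our contribution is to compute the twist, to decide when it can be removed, and to classify the twisted objects.
\end{enumerate}
\end{rmk}

\begin{rmk}
We do not address the deeper problem of which generalised representations come from representations of the fundamental group (cf. \cite{XZ}). Also, for non-proper $X$ we obtain the twisted description, but no criterion as explicit as Theorem \ref{Intro-Proper}.
\end{rmk}

\subsection{Organization}
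The results that we import are stated in \S\ref{Sec-Recollection}. The twisted correspondence is proved in \S\ref{Sec-Twisted}, and its class is computed in \S\ref{Sec-Brauer}. We prove Theorem \ref{Intro-Untwist} in \S\ref{Sec-Untwist}, and Theorems \ref{Intro-Proper} and \ref{Intro-Descent} in \S\ref{Sec-Arith}.

\subsection{Conventions and Notations}\label{Notations}
The field $K$ is complete, discretely valued and of characteristic $0$, and its residue field $\kappa$ is perfect of characteristic $p$. We normalise $|p|=p^{-1}$ and put $r_p=p^{-1/(p-1)}$. Let $E$ be the minimal polynomial of $\pi$ over $K_{\mathrm{un}}=W(\kappa)[1/p]$.

Let $\chi$ be the cyclotomic character. The fixed field of $\ker(\log\chi)$ is a $\Z_p$-extension of $K$. Denote its Galois group by $\Gamma$ and its layer of degree $p^n$ by $K_n$. Fix a topological generator $\gamma$ of $\Gamma$ and put $\ell=\log\chi(\gamma)\in2p\Z_p$. Set
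\[D_n=\{s\in\Kbar: |p^n\ell s|<r_p\}.\]
This is an additive group containing $\Z$. By Hilbert's Theorem 90, there is a basis $e_0$ of $\Kbar(1)$ with $g(e_0)=\exp(\log\chi(g))e_0$ for $g\in G_K$. Unless another basis is named, we trivialise Tate twists by $e_0$.

Let $\phi$ be an endomorphism of a vector bundle on a reduced affinoid, with weights of absolute value at most $r$, where $r\ge1$. The Cayley--Hamilton theorem gives $\|\phi^j\|=O(r^j)$. Hence $\exp(x\phi)$ converges when $|x|r<r_p$. For a Higgs--Sen bundle we then have
\begin{equation}\label{Equ-Commute}
\exp(x\phi)\,\theta=\exp(x)\,\theta\exp(x\phi).
\end{equation}
We say that $\phi$ has \emph{constant weights} if, locally on $X$, it is killed by a non-zero polynomial over $K$. Every Higgs--Sen bundle on a proper space over $K$ has constant weights.

\section{Recollection of the correspondence over $C$ and of decompletion}\label{Sec-Recollection}

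Let $X$ be smooth over $K$. A \emph{$G_K$-Higgs bundle} is a vector bundle $H$ on $X_C$ with a continuous semilinear action $\rho$ of $G_K$ and an equivariant Higgs field $\Theta:H\to H\otimes\Omega^1_X(-1)$. The following theorem extends a construction of Liu--Zhu \cite{LZ}.

\begin{thm}[{\cite[Rem. 3.2 and Thm. 3.3]{MW}}]\label{Thm-MW}
The category $\GRep$ is equivalent to the category of $G_K$-Higgs bundles on $X_C$. The equivalence preserves ranks, tensor products and duals, and commutes with restriction to open subspaces.
\end{thm}

From now on we identify the two categories. Write $\Rep_G(B)$ for the category of finite projective $B$-modules with a continuous semilinear action of $G$.

\begin{thm}[{\cite[Appendix A]{DLLZ}, \cite[Prop. 3.2]{Pet}, \cite[\S2]{MW}}]\label{Thm-Decompletion}
For a smooth affinoid $K$-algebra $R$, extension of scalars is an equivalence
\[\varinjlim_n\Rep_\Gamma(R\otimes_KK_n)\longrightarrow\Rep_{G_K}(R\widehat\otimes_KC).\]
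\end{thm}

The references use the tower $K(\mu_{p^n})$. Galois descent along the finite torsion subgroup of its Galois group gives the form above.

\begin{construction}\label{Construction-Sen}
Let $(H,\Theta,\rho)$ be a $G_K$-Higgs bundle over an affinoid $X=\Spa(R)$, and write $\Theta=\theta\otimes e_0^{-1}$. By Theorem \ref{Thm-Decompletion}, both $H$ and $\theta$ descend to some $R\otimes K_n$. Let $u$ be the action of $\gamma$ on the descended module. The equivariance of $\Theta$ reads $u\theta=\exp(\ell)\theta u$.

For $m\ge n$ the operators $u^{p^m}$ are linear, and they tend to $1$. So
\[\phi=(p^m\ell)^{-1}\log(u^{p^m})\]
is defined and independent of $m$ for $m\gg0$. It commutes with $u$ and satisfies $\phi\theta=\theta(\phi+1)$. After enlarging $n$, the weights lie in $D_n$ and $u^{p^n}=\exp(p^n\ell\phi)$.

The extension of $\phi$ to $H$ is the \emph{Sen operator}. It is characterised by the following property:
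\begin{enumerate}
\item[(S)] For some finite $K'/K$, the bundle $H$ has a $\phi$-stable model over $X_{K'}$ on which each $g\in G_{K'}$ acts by $\exp(\phi\log\chi(g))$.
\end{enumerate}
Indeed, by Theorem \ref{Thm-Decompletion}, two such models agree over a larger finite extension. For the same reason, $\phi$ commutes with all morphisms. It therefore glues over any smooth $X$, and $\rD(V)=(H,\theta,\phi)$ is the functor of \cite[Cor. 7.18]{MW}.

Since $\phi$ commutes with $\rho$, its characteristic polynomial has coefficients in $\calO(X)$. We call it the \emph{Sen polynomial} of $V$. Its roots at classical points are the \emph{weights} of $V$.
\end{construction}

\section{Generalised representations as twisted Higgs--Sen bundles}\label{Sec-Twisted}

In this section we show that the level $n$ in Construction \ref{Construction-Sen} depends only on the weights.

\begin{dfn}\label{Dfn-Twisted}
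A \emph{twisted Higgs--Sen bundle of level $n$} on $X$ is a Higgs--Sen bundle $(H,\theta,\phi)$ on $X_{K_n}$ with weights in $D_n$, together with a $\gamma$-semilinear automorphism $u$ of $H$ such that
\[u\phi=\phi u,\qquad u\theta=\exp(\ell)\,\theta u,\qquad u^{p^n}=\exp(p^n\ell\phi).\]
Morphisms commute with $\theta$, $\phi$ and $u$. We denote the category by $\HS_n^{\mathrm{tw}}(X)$.
\end{dfn}

Such an object defines a $G_K$-Higgs bundle $(H\widehat\otimes_{K_n}C,\theta\otimes e_0^{-1},\rho)$. If $g\in G_K$ has image $\gamma^{j+p^nx}$ in $\Gamma$, with $j\in\Z$ and $x\in\Z_p$, then
\[\rho(g)=u^j\exp(xp^n\ell\phi)\otimes g.\]
By (S), its Sen operator is $\phi$.

\begin{thm}\label{Thm-Twisted}
For every smooth $X$ and every $n\ge0$, this construction is a rank-preserving tensor equivalence from $\HS_n^{\mathrm{tw}}(X)$ to the category of generalised representations with weights in $D_n$. If $X$ is quasi-compact, every generalised representation arises for some $n$.
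\end{thm}

\begin{lem}\label{Lem-Level}
For $m\ge n$, extension of scalars $\HS_n^{\mathrm{tw}}(X)\to\HS_m^{\mathrm{tw}}(X)$ is fully faithful. Its essential image consists of the objects with weights in $D_n$.
\end{lem}

\begin{proof}
Take an object of level $m$ with weights in $D_n$, and put
\[v=u^{p^n}\exp(-p^n\ell\phi).\]
This operator is $\gamma^{p^n}$-semilinear and satisfies $v^{p^{m-n}}=1$. It commutes with $u$ and $\phi$, and with $\theta$ by \eqref{Equ-Commute}. So it is a descent datum for $K_m/K_n$, and $H^{v=1}$ is an object of level $n$. Morphisms commute with $v$. For an object coming from level $n$, we have $v=1\otimes\gamma^{p^n}$. Hence $H\mapsto H^{v=1}$ is a quasi-inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Twisted}]
Both sides satisfy gluing on $X$, so we may assume that $X$ is affinoid. By Theorem \ref{Thm-Decompletion} and Construction \ref{Construction-Sen}, the category of $G_K$-Higgs bundles is $\varinjlim_m\HS_m^{\mathrm{tw}}(X)$. Now apply Lemma \ref{Lem-Level}. The tensor product is given by $u\otimes u'$ and by the Leibniz rule for $\theta$ and $\phi$, and the functor preserves it. Finally, weights are bounded on a quasi-compact space.
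\end{proof}

\section{The Brauer class of a Sen weight}\label{Sec-Brauer}

For a finite order character $\psi$ of $G_{\Q_p}$ and a unit $b$ of a $\Q_p$-algebra $R$, write $(\psi,b)\in\Br(R)$ for the class of the associated cyclic algebra. This symbol is bilinear.

\begin{dfn}
Let $R$ be a commutative Banach $\Q_p$-algebra and let $f\in R$. For a sufficiently small non-zero $q\in\Z_p$, put
\[\beta(f)=\big(q^{-1}\log\chi \bmod \Z_p,\ \exp(qf)\big)\in\Br(R)[p^\infty].\]
\end{dfn}

By bilinearity, $\beta(f)$ does not depend on $q$. It is additive in $f$ and functorial in $R$. If $R$ is an affinoid $K$-algebra and $f$ takes values in $D_n$, we may take $q=p^n\ell$. Then $\beta(f)$ is the class of the Azumaya algebra
\begin{equation}\label{Equ-Cyclic}
A_n(f)=\bigoplus_{j=0}^{p^n-1}(R\otimes_KK_n)\,U^j,\qquad Ux=\gamma(x)U,\qquad U^{p^n}=\exp(p^n\ell f).
\end{equation}
Taking $n=0$ shows that $\beta$ vanishes on $\Z$.

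\subsection{A reciprocity law}
Let $L$ be complete, discretely valued and of characteristic $0$, with perfect residue field $k$ of characteristic $p$. Put $L_0=W(k)[1/p]$ and $\breve L_0=W(\overline k)[1/p]$, and let $F$ be the Frobenius of $\breve L_0$. As $\Br(k)$ has no $p$-torsion, Witt's theorem \cite[XII, \S3]{Ser} gives a residue isomorphism
\[\partial:\Br(L)[p^\infty]\xrightarrow{\ \sim\ }\Hom_{\mathrm{cts}}(G_k,\Q_p/\Z_p).\]
It is induced by the valuation $H^2(G_k,(L^{\mathrm{nr}})^\times)\to H^2(G_k,\Z)=\Hom_{\mathrm{cts}}(G_k,\Q/\Z)$. For finite $k$, the invariant of a class is the value of its residue at the arithmetic Frobenius.

\begin{thm}\label{Thm-Reciprocity}
Let $s\in L$, and choose $x\in\breve L_0$ with $Fx-x=\Tr_{L/L_0}(s)$. Then
\[\partial\beta(s)(g)=x-gx\bmod\Z_p\qquad(g\in G_k).\]
In particular, if $k$ is finite, then $\inv\,\beta(s)=-\Tr_{L/\Q_p}(s)\bmod\Z_p$.
\end{thm}

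Here $x-gx$ is fixed by $F$, so it lies in $\Q_p$, and it does not depend on the choice of $x$. The proof uses Dwork's method of describing the norm residue symbol (cf. \cite[XIII, \S5]{Ser}).

\begin{proof}
\emph{Step 1: the field $\Q_p$.} Local class field theory gives $\inv(\psi,b)=\psi(\mathrm{rec}(b))$, and $\chi(\mathrm{rec}(b))=b^{-1}$ for $b\in\Z_p^\times$ \cite[XIV]{Ser}. Hence
\begin{equation}\label{Equ-Qp}
\inv\,\beta(w)=-w\bmod\Z_p\qquad(w\in\Q_p).
\end{equation}

\emph{Step 2: reduction to $L=L_0$.} The extension $L/L_0$ is totally ramified, so the norm $(L^{\mathrm{nr}})^\times\to(L_0^{\mathrm{nr}})^\times$ preserves normalised valuations. Thus corestriction preserves residues. By the projection formula, the corestriction of $\beta(s)$ is $\beta(w)$ with $w=\Tr_{L/L_0}(s)$. It remains to compute $\partial\beta(w)$ over $L_0$.

\emph{Step 3: residues of cyclic algebras.} Since $F-1$ is surjective on $W(\overline k)$, we may assume $|x|\le|w|$. Choose $q$ with $|qw|<r_p$, and put $\psi=q^{-1}\log\chi$. Let $M/\Q_p$ be the totally ramified cyclic extension cut out by $\psi$. Let $d$ be its degree and $\sigma$ the generator with $\psi(\sigma)=1/d$.

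The field $\breve M=M\otimes_{\Q_p}\breve L_0$ carries commuting actions of $\sigma$, $F$ and $G_k$, which preserve its normalised valuation $v$. The norm $N:\breve M^\times\to\breve L_0^\times$ is surjective, because $\Br(\breve L_0)=0$. By Hilbert's Theorem 90 we can define a homomorphism
\[\vartheta:\ker N\to\Q/\Z,\qquad \vartheta(\sigma(z)/z)=v(z)/d.\]
We claim that, for a universal sign $\varepsilon$,
\begin{equation}\label{Equ-Residue}
\partial(\psi,b)(g)=\varepsilon\,\vartheta(gy/y)\qquad\text{whenever } b\in L_0^\times \text{ and } Ny=b.
\end{equation}

The right side is unchanged when $y$ is multiplied by some $\sigma(z)/z$, since $v(gz/z)=0$. So we may take $y\in ML'$, where $L'/L_0$ is a finite unramified Galois extension splitting the cyclic algebra $A$ of $(\psi,b)$. Letting the generator of $A$ act by $y\sigma$ identifies $A\otimes L'$ with $\End_{L'}(ML')$. Write $gy/y=\sigma(z_g)/z_g$ with $z_g\in ML'$. The semilinear operator $z_g\cdot g$ on $ML'$ commutes with $A$. Therefore the cocycle $z_g\,g(z_h)/z_{gh}\in L'^\times$ represents $\varepsilon[A]$. Its valuation is the coboundary of $g\mapsto v(z_g)/d$. This proves \eqref{Equ-Residue}.

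For $k=\mathbb F_p$, formula \eqref{Equ-Residue} says that
\begin{equation}\label{Equ-Dwork}
\inv(\psi,c)=\varepsilon\,\vartheta(Fy/y)\qquad\text{whenever } c\in\Q_p^\times \text{ and } Ny=c.
\end{equation}
Again the right side does not depend on $y$. Hence \eqref{Equ-Dwork} remains true when $y$ is taken in the field $\breve M$ attached to an arbitrary $k$.

\emph{Step 4: conclusion.} Choose $y_0$ with $Ny_0=\exp(qx)$. Then $y=Fy_0/y_0$ has norm $\exp(qw)$, and $y_1=gy_0/y_0$ has norm $\exp(q(gx-x))\in\Z_p^\times$. As $g$ and $F$ commute, $gy/y=Fy_1/y_1$. By \eqref{Equ-Residue}, \eqref{Equ-Dwork} and \eqref{Equ-Qp},
\[\partial\beta(w)(g)=\inv\,\beta(gx-x)=x-gx.\]
If $k$ has $p^f$ elements and $g=F^f$, then $gx-x=\Tr_{L_0/\Q_p}(w)$. This gives the last assertion.
\end{proof}

\begin{cor}\label{Cor-Nonzero}
\begin{enumerate}
\item The class $\beta(T/a)$ is non-zero over the fraction field of $K\langle T\rangle$.
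\item If $(*)$ fails, there are a finite unramified $L/K$ and an $s\in L$ with $\beta(s)\ne0$ in $\Br(L)$.
\end{enumerate}
\end{cor}

\begin{proof}
Evaluating the partial fraction expansion of $1/E$ at $0$ gives
\[\Tr_{K/K_{\mathrm{un}}}(1/a)=-1/E(0)=c/p,\qquad c\in W(\kappa)^\times.\]
Let $k/\kappa$ be a perfect extension, let $L=K\otimes_{W(\kappa)}W(k)$, and let $z\in k$. By Theorem \ref{Thm-Reciprocity}, $\beta([z]/a)$ vanishes if and only if $Y^p-Y=\overline cz$ has a solution in $k$.

For (1), take $k=\kappa(T)^{\mathrm{perf}}$ and $z=T$, and embed $K\langle T\rangle$ into $L$ by $T\mapsto[T]$. A solution would be separable over $\kappa(T)$, so it would lie in $\kappa(T)$. The order of its pole at infinity rules this out.

For (2), some finite extension $k$ of $\kappa$ has a cyclic extension of degree $p$. Artin--Schreier theory then gives a suitable $z\in k$.
\end{proof}

\subsection{Sen polynomials}
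Let $X=\Spa(R)$ be a connected smooth affinoid and let $P\in R[S]$ be monic. Write $P=\prod_iQ_i^{m_i}$, with distinct monic $Q_i$ irreducible over $\mathrm{Frac}(R)$. As $R$ is normal, $Q_i\in R[S]$. Let $F_i$ be the fraction field of the affinoid algebra $R_i=R[S]/(Q_i)$, and let $d_i$ be the index of $\beta(S)$ in $\Br(F_i)$.

\begin{prop}\label{Prop-Polynomial}
If $P$ is the Sen polynomial of a generalised representation on $X$, then $d_i\mid m_i$ for all $i$. The converse holds if $\dim X\le2$.
\end{prop}

\begin{proof}
Choose $n$ such that the roots of $P$ at classical points lie in $D_n$. Let $A_i$ be the algebra $A_n(S)$ over $R_i$. A simple module over $A_i\otimes_{R_i}F_i$ has dimension $p^nd_i$ over $F_i$.

Let $(H,\theta,\phi,u)$ be an object of level $n$ with Sen polynomial $P$. As an $R$-linear map, $\phi$ has characteristic polynomial $P^{p^n}$. So the $Q_i$-primary part of $H\otimes\mathrm{Frac}(R)$ has length $p^nm_i$. The graded pieces of its $Q_i$-adic filtration are $A_i\otimes F_i$-modules, with $U$ acting by $u$. Hence $d_i\mid m_i$.

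Conversely, choose an $A_i\otimes F_i$-module of dimension $p^nm_i$, and a finitely generated $A_i$-submodule which spans it. Let $H_i$ be the reflexive hull of this submodule over $R$. It is again an $A_i$-module. Since $R$ is regular of dimension at most two, $H_i$ is projective over $R$, and hence over $R\otimes K_n$. Put $\theta=0$, $\phi=S$ and $u=U$. This is an object of level $n$. The $p^n$-th power of its Sen polynomial is $Q_i^{p^nm_i}$. So $\bigoplus_iH_i$ has Sen polynomial $P$.
\end{proof}

\section{Removing the twist}\label{Sec-Untwist}

This section is devoted to Theorem \ref{Intro-Untwist}. We treat two cases together:
\begin{enumerate}
\item[(a)] objects whose weights satisfy $|s|<|a|^{-1}$;
\item[(b)] objects with constant weights, assuming $(*)$.
\end{enumerate}
If $X$ is proper and $(*)$ holds, every object on either side belongs to case (b).

\begin{thm}\label{Thm-Untwist}
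Let $X$ be smooth over $K$. In each of the cases {\rm(a)} and {\rm(b)}, there is an equivalence $\rS$ from Higgs--Sen bundles on $X$ to generalised representations on $X$. It preserves ranks, tensor products and duals. For a suitable basis $e$ of $C(1)$, independent of $X$, the composite $\rD\circ\rS$ is extension of scalars to $C$.
\end{thm}

Case (b) needs a cocycle that raises the cyclotomic character to an arbitrary algebraic power.

\begin{lem}\label{Lem-Exponential}
Assume $(*)$. There are homomorphisms $k_g:\Kbar\to\Kbar^\times$, for $g\in G_K$, such that
\[k_{gh}(s)=k_g(s)\cdot g\big(k_h(g^{-1}s)\big).\]
For each $s$, the function $g\mapsto k_g(s)$ is continuous, and it equals $\exp(s\log\chi(g))$ for $g$ near $1$.
\end{lem}

\begin{proof}
The group $1+\mathfrak m_{\Kbar}$ is divisible. So $\exp$ extends from $\{|s|<r_p\}$ to a homomorphism $\mathrm{Exp}:\Kbar\to1+\mathfrak m_{\Kbar}$, which is a section of $\log$. Put $k'_g(s)=\mathrm{Exp}(s\log\chi(g))$. The coboundary of $k'$ is
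\[c(g,h)(s)=\frac{g(\mathrm{Exp}(g^{-1}x))}{\mathrm{Exp}(x)},\qquad x=s\log\chi(h).\]
This element has logarithm zero, so it lies in $\mu_{p^\infty}$. The quotient on the right is a homomorphism in $x$ and is trivial for $|x|<r_p$. Hence, for fixed $s$, it is locally constant in $(g,h)$.

As a $\Q[G_K]$-module, $\Kbar$ is a union of finite-dimensional representations with finite image. It is therefore a direct sum of such representations $W_i$. With the topology of pointwise convergence, $\Hom(W_i,\mu_{p^\infty})$ is the $p$-adic representation $W_i^\vee\otimes_\Q\Q_p(1)$. The restriction of $c$ to $W_i$ is a continuous $2$-cocycle with values in it. By compactness, these values lie in a stable $\Z_p$-lattice $\Lambda$.

Condition $(*)$ says that $\mathrm{cd}_p(G_\kappa)=0$. Hence $\mathrm{cd}_p(G_K)\le1$ \cite[II, \S4.3]{SerCG}. The groups $H^2(G_K,\Lambda/p^m)$ therefore vanish, and the transition maps between the groups $H^1(G_K,\Lambda/p^m)$ are surjective. It follows that $H^2_{\mathrm{cts}}(G_K,\Lambda)=0$.

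Thus $c$ is the coboundary of a cochain $\eta$ with values in $\prod_i\Hom(W_i,\mu_{p^\infty})$, and each function $g\mapsto\eta_g(s)$ is locally constant. Since $c(1,1)=1$, we have $\eta_1=1$. Take $k_g=k'_g/\eta_g$.
\end{proof}

\begin{construction}\label{Construction-k}
Let $\phi$ be an endomorphism of a vector bundle on $X_C$. We assume that its characteristic polynomial has coefficients in $\calO(X)$ and that its weights are as in (a) or (b). We define automorphisms $k_g(\phi)$, depending continuously on $g$, and a basis $e$ of $C(1)$.

\emph{Case} (a). Formula (6.1) of \cite{MW} provides $\mu\in C$, denoted there by $(\zeta_p-1)\lambda$, such that
\[|\mu|=r_p,\qquad \chi(g)\mu/g(\mu)=1+a\mu c(g),\]
where $c:G_K\to\Z_p$ is the Kummer cocycle of $\pi$. Put $e=-t/\mu$, where $t$ is a basis of $\Z_p(1)$, and
\[k_g(\phi)=\exp\big(\phi\log(1+a\mu c(g))\big).\]
On an affinoid, the weights are bounded by some $r<|a|^{-1}$, by the maximum principle. So the series converges.

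\emph{Case} (b). Let $k_g(\phi)$ act on the generalised $s$-eigenspace of $\phi$ by
\[k_g(s)\exp\big((\phi-s)\log\chi(g)\big),\]
with $k_g$ as in Lemma \ref{Lem-Exponential}. The cocycle $k_g(1)/\chi(g)$ is trivial on an open subgroup. By Hilbert's Theorem 90, there is a basis $e$ of $\Kbar(1)$ with $g(e)=k_g(1)e$.
\end{construction}

\begin{lem}\label{Lem-k}
In both cases $g(e)=k_g(1)e$, and the following hold. Here $T$ denotes any $g$-semilinear automorphism commuting with $\phi$.
\begin{enumerate}
\item The operator $k_g(\phi)$ is functorial in $\phi$, and $k_g(\phi\otimes1+1\otimes\phi')=k_g(\phi)\otimes k_g(\phi')$. In particular, $k_g(\phi)\theta=k_g(1)\theta k_g(\phi)$ on a Higgs--Sen bundle.
\item We have $k_{gh}(\phi)=k_g(\phi)\cdot Tk_h(\phi)T^{-1}$.
\item Over an affinoid of $X$, there is an invertible power series $Z$ in $\phi$ such that, for $g$ in an open subgroup of $G_K$,
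\[k_g(\phi)=\exp(\phi\log\chi(g))\cdot Z^{-1}TZT^{-1}.\]
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), the function $1+a\mu c(g)=g(e)/e$ is a cocycle, which gives (1) and (2). For (3), write $\mu=\mu_0/z$ with $\mu_0\in\Kbar$ and with $z$ so close to $1$ that $Z=\exp(\phi\log z)$ converges. If $g$ fixes $\mu_0$ and is close to $1$, then
\[\log(1+a\mu c(g))=\log\chi(g)+g(\log z)-\log z,\]
and (3) follows.

In case (b), the operator $T$ carries the generalised $s$-eigenspace to the generalised $g(s)$-eigenspace. All three assertions then follow from Lemma \ref{Lem-Exponential}, with $Z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Untwist}]
For a Higgs--Sen bundle on $X$, define
\[\rS(H,\theta,\phi)=(H_C,\ \theta\otimes e^{-1},\ \rho),\qquad \rho(g)=k_g(\phi)\circ(1\otimes g).\]
By Lemma \ref{Lem-k}(1) and (2), this is a $G_K$-Higgs bundle, and $\rS$ is a tensor functor. By Lemma \ref{Lem-k}(3), locally on $X$ a small open subgroup $G_{K'}$ acts on the model $Z^{-1}H_{K'}$ by $\exp(\phi\log\chi(g))$. So the Sen operator is $\phi$, by (S).

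Conversely, let $(H,\theta\otimes e^{-1},\rho)$ be a $G_K$-Higgs bundle whose Sen operator $\phi$ is as in (a) or (b). Put
\[\rho'(g)=k_g(\phi)^{-1}\rho(g).\]
By Lemma \ref{Lem-k}(1) and (2), this is a semilinear action which commutes with $\phi$ and $\theta$. Over an affinoid $\Spa(R)$ of $X$, choose a model $H'$ as in (S), with $K'/K$ large and Galois. For $g\in G_{K'}$, Lemma \ref{Lem-k}(3) gives
\[\rho'(g)=Z\circ\exp(-\phi\log\chi(g))\rho(g)\circ Z^{-1}.\]
So $\rho'(G_{K'})$ fixes the model $ZH'$ pointwise. By the Ax--Sen--Tate theorem and the choice of an orthonormal basis of $R$, we have $(R\widehat\otimes C)^{G_{K'}}=R\otimes K'$. Hence $ZH'$ is the module of all $G_{K'}$-invariants.

Finite Galois descent now shows that the $\rho'(G_K)$-invariants form a model of $(H,\theta,\phi)$ over $X$. Morphisms commute with Sen operators, so this construction is functorial. It is quasi-inverse to $\rS$.
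\end{proof}

\begin{cor}\label{Cor-Sharp}
No generalised representation of rank one on the closed unit disc has Sen operator $T/a$. If $(*)$ fails, there are a finite $L/K$ and an $s\in L$ such that no generalised representation of rank one on $\Spa(L)$ has Sen operator $s$.
\end{cor}

\begin{proof}
Combine Corollary \ref{Cor-Nonzero} with Proposition \ref{Prop-Polynomial}.
\end{proof}

Since $(\calO,0,T/a)$ and $(\calO,0,s)$ are Higgs--Sen bundles, this completes the proof of Theorem \ref{Intro-Untwist}.

\section{Arithmetic Higgs bundles}\label{Sec-Arith}

\subsection{The essential image of $\rD$}
Let $X$ be smooth and proper over an arbitrary $K$. Put $\HS(X_{\Kbar})=\varinjlim_L\HS(X_L)$, where $L/K$ is finite. The Hom spaces in this category are finite-dimensional and commute with extension of scalars to $C$. So the Krull--Schmidt theorem holds over $\Kbar$ and over $C$. Moreover, distinct indecomposable objects over $\Kbar$ remain distinct and indecomposable over $C$.

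\begin{construction}\label{Construction-ob}
Let $I\in\HS(X_{\Kbar})$ be indecomposable. The stabiliser of its isomorphism class is an open subgroup $G_{K_I}$ of $G_K$. For $g\in G_{K_I}$, choose $g$-semilinear automorphisms $T^I_g$ of $I$, all coming from a model over one finite Galois extension of $K_I$. Then
\[T^I_gT^I_h=c_I(g,h)\,T^I_{gh},\qquad c_I(g,h)\in\mathrm{Aut}(I).\]
The image $\overline c_I$ of $c_I$ in $(\End(I)/\rad)^\times=\Kbar^\times$ is a $2$-cocycle. Its class $\ob(I)\in\Br(K_I)$ is independent of the choices.

The sum of the generalised eigenspaces of $\phi$ over one class modulo $\Z$ is a direct summand of $I$. So the weights of $I$ lie in one class $s_I+\Z$. For $g\in G_{K_I}$ we have $g(s_I)-s_I\in\Z$. This integer is zero, because $s_I$ has a finite orbit. Thus $s_I\in K_I$. As $\beta$ vanishes on $\Z$, the index $d(I)$ of $\beta(s_I)-\ob(I)\in\Br(K_I)$ is well defined.
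\end{construction}

\begin{thm}\label{Thm-Proper}
Every generalised representation on $X$ is a finite direct sum of indecomposable ones. The isomorphism classes of indecomposable $V$ are in bijection with the $G_K$-orbits $O$ of isomorphism classes of indecomposable objects of $\HS(X_{\Kbar})$. The bijection is characterised by
\[\rD(V)\cong\bigoplus_{I\in O}I_C^{\oplus d(I)}.\]
\end{thm}

Theorem \ref{Intro-Proper} follows from this and the Krull--Schmidt theorem. Its last assertion uses Theorem \ref{Thm-Reciprocity} and the equality of period and index over a local field.

If $V$ corresponds to $(H,\theta,\phi,u)\in\HS_n^{\mathrm{tw}}(X)$, put $\overline V=(H,\theta,\phi)\otimes_{K_n}\Kbar$. Then $\rD(V)=\overline V_C$. We need two lemmas.

\begin{lem}\label{Lem-Hom}
We have $\Hom(V,V')\otimes_K\Kbar=\Hom(\overline V,\overline{V'})$.
\end{lem}

\begin{proof}
Choose a common level $n$. The rule $f\mapsto u'fu^{-1}$ is a $\gamma$-semilinear automorphism of $\Hom_{\HS(X_{K_n})}(H,H')$. Its $p^n$-th power is the identity, since $f\phi=\phi'f$. Its fixed space is $\Hom(V,V')$, by Theorem \ref{Thm-Twisted}. Apply Galois descent.
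\end{proof}

Choose a $G_K$-invariant $\Q$-linear form $\lambda:\Kbar\to\Q$ with $\lambda(1)=1$. For example, compose the normalised trace to $K$ with a linear form on $K$. For an endomorphism $\phi$ which is algebraic over $K$, let $\delta$ act on the generalised $s$-eigenspace by the scalar $s-\lfloor\lambda(s)\rfloor$.

This function of $s$ is Galois equivariant, so $\delta\in K[\phi]$. It is invariant under $s\mapsto s+1$, so on a Higgs--Sen bundle $\delta$ commutes with $\theta$. It also commutes with all morphisms. The operator $\phi-\delta$ has integer eigenvalues, so $\exp(\ell(\phi-\delta))$ is defined.

\begin{lem}\label{Lem-w}
Let $(H,\theta,\phi)\in\HS(X_{K_n})$ have weights in $D_n$. The formula $u=w\exp(\ell(\phi-\delta))$ is a bijection between the operators $u$ of Definition \ref{Dfn-Twisted} and the $\gamma$-semilinear automorphisms $w$ which commute with $\theta$ and $\phi$ and satisfy $w^{p^n}=\exp(p^n\ell\delta)$.
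\end{lem}

\begin{proof}
Both $u$ and $w$ commute with $K[\phi]$, and $(\phi-\delta)\theta=\theta(\phi-\delta+1)$. The claim follows from \eqref{Equ-Commute}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Proper}]
By Lemma \ref{Lem-Hom}, the algebra $\End(V)$ is finite-dimensional over $K$. Idempotents split, so the first assertion holds.

\emph{Step 1: the summands of $\overline V$.} Let $V$ be indecomposable. Then $\Delta=\End(V)/\rad$ is a division algebra. Let $L$ be its centre and let $d^2=\dim_L\Delta$. In characteristic zero, radicals commute with extension of scalars. So Lemma \ref{Lem-Hom} gives
\[\End(\overline V)/\rad=\prod_{\iota:L\to\Kbar}\Delta\otimes_{L,\iota}\Kbar\cong\prod_\iota\mathrm M_d(\Kbar),\]
where $\iota$ runs over the $K$-embeddings. Hence $\overline V\cong\bigoplus_\iota I_\iota^{\oplus d}$, with pairwise non-isomorphic indecomposable $I_\iota$.

Let $V'$ be indecomposable and not isomorphic to $V$. Every composite $V\to V'\to V$ lies in the radical. By Lemma \ref{Lem-Hom}, the same holds for $\overline V$ and $\overline{V'}$. So they have no common summand.

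\emph{Step 2: the Galois action.} Let $w$ be attached to $V$ by Lemma \ref{Lem-w}. For $g\in G_K$, define $0\le j(g)<p^n$ by $g|_{K_n}=\gamma^{j(g)}$. Then $T_g=w^{j(g)}\otimes g$ is a $g$-semilinear automorphism of $\overline V$, and
\begin{equation}\label{Equ-Carry}
T_gT_h=\exp(p^n\ell\delta)^{\epsilon(g,h)}T_{gh},\qquad \epsilon(g,h)=\frac{j(g)+j(h)-j(gh)}{p^n}.
\end{equation}
Conjugation by $T_g$ acts on $\End(V)\otimes\Kbar$ by $1\otimes g$. It follows that $g$ carries the class of $I_\iota$ to that of $I_{g\iota}$. So the $I_\iota$ form one orbit, and $K_{I_\iota}=\iota(L)$.

\emph{Step 3: the multiplicity.} Fix $I=I_\iota$. We may choose $s_I$ so that $\delta$ acts on $I$ by $s_I$. On $G_{K_I}$, the function
\[\alpha(g,h)=\exp(p^n\ell s_I)^{\epsilon(g,h)}\]
is the standard cocycle of the cyclic algebra \eqref{Equ-Cyclic}. So it represents $\beta(s_I)$.

Let $W$ be the quotient of $\Hom(I,\overline V)$ by the subspace of maps which are not split injective. It has dimension $d$, and $\End(W)=\Delta\otimes_{L,\iota}\Kbar$. For $g\in G_{K_I}$, the rule $f\mapsto T_gf(T^I_g)^{-1}$ induces a $g$-semilinear automorphism $S_g$ of $W$. By \eqref{Equ-Carry},
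\[S_gS_h=\alpha(g,h)\,\overline c_I(g,h)^{-1}S_{gh}.\]
Conjugation by the $S_g$ is a descent datum on $\End(W)$ with fixed algebra $\Delta$. Hence $[\Delta]=\pm(\beta(s_I)-\ob(I))$. As $\Delta$ is a division algebra, $d=d(I)$.

\emph{Step 4: every orbit occurs.} Given $I$, choose a model over a finite extension of $K$ and push it forward to $X$. This gives $H_0\in\HS(X)$ such that $I$ is a summand of $H_0\otimes\Kbar$. For large $n$, put $H=(H_0\otimes K_n)^{\oplus p^n}$ and
\[w(x_1,\dots,x_{p^n})=\big(\exp(p^n\ell\delta)\gamma x_{p^n},\ \gamma x_1,\dots,\gamma x_{p^n-1}\big).\]
By Lemma \ref{Lem-w} and Theorem \ref{Thm-Twisted}, this defines a generalised representation $V$ such that $I$ is a summand of $\overline V$. Some indecomposable summand of $V$ then corresponds to the orbit of $I$.
\end{proof}

\subsection{The field of definition of $\rD(V)$}
We say that $\rD(V)$ is \emph{defined over $K$} if, for some trivialisation of $C(1)$, it is the base change of a Higgs--Sen bundle on $X$. By Theorem \ref{Thm-Twisted}, it is defined over $K_n$ as soon as its weights lie in $D_n$.

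\begin{thm}\label{Thm-Descent}
If $(*)$ holds and $X$ is smooth and proper, then $\rD(V)$ is defined over $K$ for every $V$. On each of the following spaces there is a $V$ for which $\rD(V)$ is not defined over $K$:
\begin{enumerate}
\item the closed unit polydisc of dimension three, for any $K$;
\item any abelian threefold over a suitable finite unramified extension $L$ of $K$, viewed as a space over $K$, if $(*)$ fails.
\end{enumerate}
In both cases $X$ can be taken to have good reduction.
\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{Thm-Untwist}.

In both cases $\Omega^1_X$ has a global basis $\omega_0,\omega_1,\omega_2$. In case (1), put $f=T_1/a$. In case (2), take $L$ and $f=s$ as in Corollary \ref{Cor-Nonzero}(2). For large $n$, consider the sheaf of Azumaya algebras $A=A_n(f)$ on $X$. It is not the endomorphism algebra of a vector bundle. This follows from Corollary \ref{Cor-Nonzero}, by restriction to the first coordinate axis in case (1) and to the origin in case (2).

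Let $\xi$ generate $K_n$ over $K$, so that $\xi$ and $U$ generate $A$. Regard $H=A\oplus A$ as a vector bundle of rank $2p^n$ on $X_{K_n}$ by left multiplication. Define
\begin{align*}
\phi(x,y)&=(fx,\ (f+1)y),\\
u(x,y)&=(Ux,\ \exp(\ell)Uy),\\
\theta(x,y)&=(0,x)\otimes\omega_0+(0,x\xi)\otimes\omega_1+(0,xU)\otimes\omega_2.
\end{align*}
Left and right multiplications commute, and any two components of $\theta$ compose to zero. So this is an object of $\HS_n^{\mathrm{tw}}(X)$. Let $V$ be the corresponding generalised representation.

Suppose that $\rD(V)$ is the base change of $(H',\theta',\phi')\in\HS(X)$, up to scaling $\theta$ by an element of $C^\times$. Then $H'=H'_0\oplus H'_1$, where $H'_j=\ker(\phi'-f-j)$ has rank $p^n$. Write $\theta'=\sum_i\theta'_i\otimes\omega_i$. The map $\theta'_0:H'_0\to H'_1$ is an isomorphism.

The endomorphisms $(\theta'_0)^{-1}\theta'_1$ and $(\theta'_0)^{-1}\theta'_2$ of $H'_0$ are unaffected by the scaling. Over $X_C$ they become right multiplication by $\xi$ and by $U$. They therefore define a homomorphism $A^{\mathrm{op}}\to\mathcal End(H'_0)$ on $X$. Both sides are Azumaya algebras of degree $p^n$, so this is an isomorphism. This contradicts the choice of $A$.
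\end{proof}

\begin{thebibliography}{AHLB}

\bibitem[AHLB]{AHLB} J. Ansch\"utz, B. Heuer, A.-C. Le Bras, \emph{The small $p$-adic Simpson correspondence in terms of moduli spaces}, arXiv:2312.07554.

\bibitem[ALRS]{ALRS} J. Ansch\"utz, A.-C. Le Bras, J. E. Rodr\'iguez Camargo, P. Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

\bibitem[Bha]{Bha} B. Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Fal]{Fal} G. Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).

\bibitem[GMW]{GMW} H. Gao, Y. Min, Y. Wang, \emph{Prismatic crystals and $p$-adic Riemann--Hilbert correspondence}, preprint (2024).

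\bibitem[Heu]{Heu} B. Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025).

\bibitem[LZ]{LZ} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[MW]{MW} Y. Min, Y. Wang, \emph{$p$-adic Simpson correspondence via prismatic crystals}, arXiv:2201.08030.

\bibitem[Pet]{Pet} A. Petrov, \emph{Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, Duke Math. J. 172 (2023).

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Cartier duality for gerbes of vector bundles}, arXiv:2512.24967.

\bibitem[Sen]{Sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980).

\bibitem[Ser1]{Ser} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer (1979).

\bibitem[Ser2]{SerCG} J.-P. Serre, \emph{Galois cohomology}, Springer (1997).

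\bibitem[Shi]{Shi} K. Shimizu, \emph{Constancy of generalized Hodge--Tate weights of a local system}, Compos. Math. 154 (2018).

\bibitem[XZ]{XZ} D. Xu, X. Zhu, \emph{$p$-adic representations for rank-two nilpotent Higgs bundles}, arXiv:2611.39643.

\end{thebibliography}

\end{document}
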